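\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\rd}{{\rm d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{{\bf 1}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cW}{{\cal W}}

\begin{document}

\title{Derivation of the nonlinear Schr\"odinger equation\\
from Coulomb matter in the thermodynamic limit}
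\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study neutral matter made of electrons and bosonic nuclei, with fixed masses and charges and with the exact Coulomb interaction. We prove that at high density the local density matrices of the nuclei factorize and follow the nonlinear Hartree equation. The error bound is uniform in the volume, so the thermodynamic limit may be taken first. The result covers arbitrary finite times and solutions with vortices. It applies in particular to the true ground state driven by an external potential. The main tools are a relative energy built from local projections and a rigidity estimate for the Fermi sea.
\end{abstract}

\section{Introduction}

The nonlinear Schr\"odinger equation is used as a law of bulk matter. It should hold in a sample of any size, and it should follow from the Hamiltonian of the electrons and nuclei in that sample. Its derivations from Coulomb systems start from a different model, in which $N$ bosons occupy a region of order one and the force between them is divided by $N$. In this paper we start from the Hamiltonian of electrons and nuclei itself, and we let the number of particles be arbitrarily large at a given density.

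The theory of the mean field model goes back to Hepp \cite{H}, Ginibre and Velo \cite{GV} and Spohn \cite{Sp}. Following work of Bardos, Golse and Mauser \cite{BGM}, Erd\H os and Yau \cite{EY} derived the Hartree equation for the Coulomb potential and product initial data. They mentioned dense systems of bosonic ions as a motivation. Rates of convergence were later found in \cite{RS,KP,CLS}, and the Gross--Pitaevskii equation was derived in \cite{ESY}. Golse and Paul \cite{GP} combined the Coulomb mean field limit with the classical limit for monokinetic data. For classical point charges in three dimensions, the mean field limit from general smooth data was recently obtained for short times by He and Lin \cite{HL}. In all these results the interaction is scaled with the total number of particles.

Less is known about extended systems. Deckert, Fr\"ohlich, Pickl and Pizzo \cite{DFPP} and Petrat, Pickl and Soffer \cite{PPS} treat bosons with a regular short range potential, in a volume bounded by a power of the density. Fresta, Porta and Schlein \cite{FPS} obtain bounds independent of the volume for fermions with a smooth potential. For Coulomb systems in the bulk there is a well developed static theory. It includes the stability of matter \cite{DL,LT} and the work of Lieb and Solovej \cite{LS} on Foldy's law \cite{Fo} for bosons in a rigid background. We know of no earlier derivation of a nonlinear Schr\"odinger equation from a Coulomb system in the thermodynamic limit, even with a rigid background.

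The reason to expect such an equation is a separation of scales. At density $n$ the quantum and the electrostatic forces on the nuclei balance at the length $n^{-1/4}$, and a cell of this size contains about $n^{1/4}$ nuclei. The electrons screen only at the larger length $n^{-1/6}$. Hence at high density the nuclei in each cell should form a condensate which moves in its own field and in that of an almost uniform Fermi sea. Condensates of this type are discussed, for example, in \cite{GR}.

There are three difficulties. First, the usual measure of condensation is the number of particles outside a single wave function \cite{Pi}. In a large sample distant cells can lose their relative phase at almost no cost in energy, so this number cannot be controlled by the energy. We compare the state with the Hartree solution in each cell separately, up to a complex factor. We choose the comparison so that it differs from the kinetic energy by local operators of finite rank. After the Coulomb energy of the charge fluctuations is added, the singular force cancels from the time derivative. We never divide by the Hartree solution, so it may have zeros.

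Second, the kinetic energy of the electrons is much larger than the energy that we have to resolve, and the electrons are attracted by the point nuclei. We show that the kinetic energy in excess of the Fermi sea controls the local electron number. Only a vanishing fraction of the kinetic energy is needed to prevent collapse.

Third, dense neutral clusters cost no electrostatic energy. The energy therefore does not bound the second moment of the local particle number, which a direct estimate of the time derivative would require. We switch off the finite rank operators in overcrowded cells and estimate the flux into these cells. This changes only the functional, and the dynamics is never cut off.

Several ingredients are borrowed. Our functional combines Pickl's counting method \cite{Pi} with the modulated energy of Serfaty and Duerinckx \cite{Se}, which was used for quantum systems in \cite{GP}. Averaging over a sliding cell comes from \cite{CLY,LS}. The decomposition of the Coulomb potential into balls, and its use for stability, are due to Fefferman and de la Llave \cite{FL}. The one-body estimate for the Fermi sea is an elementary version of the argument of Frank, Lewin, Lieb and Seiringer \cite{FLLS}.

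Our result concerns local observables. We do not prove off-diagonal long range order across the whole sample, and we do not treat gravitational forces.

\section{Many-body Schr\"odinger evolution of dense matter}

We take $N$ spinless bosonic nuclei of mass $M>0$ and charge $Z\in\mathbb N$, together with $ZN$ electrons, in a periodic box. In atomic units the Hamiltonian is the sum of the kinetic energies $-\Delta/(2M)$ and $-\Delta/2$ and of the periodic Coulomb energies of all pairs. The numbers $M$ and $Z$ are fixed. If $n$ is the density of the nuclei, put
$$
 \ell=(4\pi Z^2Mn)^{-1/4},\qquad \omega=(4\pi Z^2n/M)^{1/2},\qquad
 \rho=n\ell^3=(4\pi Z^2M)^{-3/4}n^{1/4}.
$$
We measure lengths in units of $\ell$ and times in units of $\omega^{-1}$. The box becomes $\Lambda=(\mathbb R/L\mathbb Z)^3$ with $N=\rho L^3$, and the Hamiltonian becomes
\begin{equation}\label{eq:HC}
 H_C=T_b+T_e+\frac1\rho\sum_{\alpha<\beta}q_\alpha q_\beta\,G(r_\alpha-r_\beta),
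\end{equation}
where
$$
 T_b=-\frac12\sum_{j=1}^N\Delta_{x_j},\qquad
 T_e=-\frac M2\sum_{a=1}^{ZN}\Delta_{y_a},\qquad
 G(x)=\frac1{L^3}\sum_{p\ne0}\frac{e^{ipx}}{p^2}.
$$
Here $r_\alpha$ runs through the nuclei $x_j$, with $q_\alpha=1$, and the electrons $y_a$, with $q_\alpha=-1/Z$. Momenta belong to $(2\pi/L)\mathbb Z^3$. We write $|x|$ for the distance on $\Lambda$. By scaling, $|G(x)|\le C/|x|$ uniformly in $L$. The Hilbert space is
$L^2_{\rm sym}(\Lambda^N)\otimes\bigwedge^{ZN}L^2(\Lambda;\mathbb C^2)$, and $E_0$ denotes the lowest eigenvalue of $H_C$.

The factor $1/\rho$ in \eqref{eq:HC} comes from the change of units alone. The thermodynamic limit is $L\to\infty$ with $\rho$ fixed.

We allow a smooth real external potential $U(t,x)$, which acts on all charges:
$$
 H(t)=H_C+\sum_\alpha q_\alpha U(t,r_\alpha),\qquad i\partial_t\Gamma_t=[H(t),\Gamma_t].
$$
The state $\Gamma_t$ may be pure or mixed, and it always has finite kinetic energy. We write $\la\,\cdot\,\ra_t$ for expectations in $\Gamma_t$. The limiting equation is
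\begin{equation}\label{eq:NLS}
 i\partial_t\ph_t=h_t\ph_t,\qquad h_t=-\tfrac12\Delta+W_t,\qquad W_t=U_t+G*|\ph_t|^2,
\end{equation}
with the normalization $\int_\Lambda|\ph_t|^2=L^3$.

\begin{definition}
Let $A\ge1$. A smooth solution of \eqref{eq:NLS} is $A$-regular on $[0,T]$ if for all $t\in[0,T]$ and $z\in\Lambda$
$$
 \|\ph_t\|_{C^4}+\|W_t\|_{C^2}+\|\partial_tW_t\|_\infty\le A,\qquad
 \int_{B(z,A)}|\ph_t|^2\ge A^{-1}.
$$
\end{definition}

The second condition excludes arbitrarily large empty regions, but it allows zeros.

We now define the local density matrices. Let $\gamma_t$ be the one-particle density matrix of the nuclei, with trace $N$. For a ball $B$, let $N_B$ be the number of nuclei in $B$. The state $\gamma^{(k)}_{t,B}$ of $k$ nuclei picked at random in $B$ is defined by
$$
 \Tr O\gamma^{(k)}_{t,B}=\Big\la\frac{\one(N_B\ge k)}{N_B(N_B-1)\cdots(N_B-k+1)}
 \sum_{j_1,\dots,j_k\ {\rm distinct}}O_{j_1\dots j_k}\Big\ra_t .
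$$
Here $O$ is a bounded operator on $L^2(B)^{\otimes k}$, extended by zero, so that $O_{j_1\dots j_k}$ commutes with $N_B$. Let $\pi_{t,B}$ be the orthogonal projection onto $\one_B\ph_t$. Our error parameter is
$$
 \eta=\rho^{-2/3}\log\rho+N^{-1/3}.
$$

\begin{theorem}\label{thm:main}
Let $\ph_t$ be $A$-regular on $[0,T]$. Assume one of the following.
\begin{itemize}
\item[(a)] $\Gamma_0$ is the product of the condensate $(L^{-3/2}\ph_0)^{\otimes N}$ and a Slater determinant of plane waves minimizing $T_e$. In this case put $\delta=0$.
\item[(b)] $\ph_0=1$, and $\Gamma_0$ is any state with $\la H_C\ra_0\le E_0+\delta N$.
\end{itemize}
Let $R\ge2A$, $L\ge10R$ and $\rho\ge\rho_0$. Then for all $t\in[0,T]$ and $k\ge1$, with $B=B(z,R)$,
\begin{align}
 \frac1{L^3}\int_\Lambda\Tr\Big|\rho^{-1}\one_B\gamma_t\one_B-|\one_B\ph_t\ra\la\one_B\ph_t|\Big|\,\rd z
 &\le C_Re^{Ct}\sqrt{\delta+\eta},\label{eq:main1}\\
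 \frac1{L^3}\int_\Lambda\Tr\Big|\gamma^{(k)}_{t,B}-\pi_{t,B}^{\otimes k}\Big|\,\rd z
 &\le C_Re^{Ct}\sqrt{k(\delta+\eta)}.\label{eq:main2}
\end{align}
The constants $\rho_0$ and $C$ depend only on $A,M,Z$, and $C_R$ depends in addition on $R$. None of them depends on $L$ or $N$.
\end{theorem}

For periodic data the regularity assumption holds on every finite time interval, uniformly in $L$ (Lemma \ref{lem:periodic}). This gives the following statement.

\begin{corollary}\label{cor:per}
Let $\ph_0$ and $U$ be smooth and $L_0\mathbb Z^3$-periodic in space, and let $L\to\infty$ through multiples of $L_0$ at fixed density $n$. Let $\Gamma_0$ be as in (a), or let $\ph_0=1$ and let $\Gamma_0$ be a ground state of $H_C$. Then for every $T$, $k$ and sufficiently large $R$, the left sides of \eqref{eq:main1} and \eqref{eq:main2} satisfy
$$
 \limsup_{L\to\infty}\ \sup_{t\le T}\ (\cdots)\le C\,n^{-1/12}\sqrt{\log n}
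$$
for all large $n$, with $C$ independent of $n$.
\end{corollary}

\noindent{\it Remark 1:} No condensation is assumed in case (b), and neither $U$ nor $\ph_0-1$ has to be small. An admissible datum with vortex lines is $\ph_0(x)=\cos x^1+i\cos x^2$. More general initial states are covered by Theorem \ref{thm:stab}.

\medskip\noindent{\it Remark 2:} The electrons may be replaced by a rigid uniform background. One then obtains the periodic version of the repulsive Hamiltonian of \cite{EY}, with the coupling $1/N$ replaced by $L^3/N$. The theorem holds for this model with $\eta=\rho^{-2/3}$. The proof is the same, with all electronic terms omitted.

\medskip\noindent{\it Remark 3:} We do not claim that the rate is optimal. Foldy's theory suggests $\rho^{-1}$ in place of $\eta$. The condition $\rho\gg1$ means $n\gg(Z^2M)^3$. The theorem concerns the nonrelativistic Hamiltonian, and it ignores the relativistic and nuclear effects present in nature at such densities.

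\medskip\noindent{\it Convention:} Positive constants $c,C$ depend only on $A,M,Z$ and on the parameters shown as subscripts. We take $\rho$ large depending on $A,M,Z$. Operator inequalities are meant for quadratic forms. For a function $\psi\in C_c^\infty(B(0,3A))$ we write $\psi_z=\psi(\cdot-z)$. For a measure $\nu$ we write $\nu(f)=\int f\,\rd\nu$.

\section{Relative energy of a many-body state}\label{sec:rel}

In this section the time is fixed and $\ph=\ph_t$. Choose a real function $\chi\in C_c^\infty(B(0,2A))$ which is a positive constant on $B(0,A)$ and satisfies $\int\chi^2=1$. Put $B_z=B(z,2A)$ and $m_z=\int\chi_z^2|\ph|^2$. Then $c\le m_z\le C$.

For $f\in H^1(\Lambda)$ we define the local coefficient along $\ph$ and the remainder by
$$
 b_z=b_z(f)=m_z^{-1}\la\chi_z^2\ph,f\ra,\qquad f^z=f-b_z\ph .
$$
They satisfy
\begin{equation}\label{eq:orth}
\begin{gathered}
 \la\chi_z^2\ph,f^z\ra=0,\qquad \|\chi_zf\|^2=m_z|b_z|^2+\|\chi_zf^z\|^2,\\
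 |b_z|+\|f^z\|_{L^2(B_z)}\le C\|f\|_{L^2(B_z)} .
\end{gathered}
\end{equation}
With $e(f)=\frac12|\nabla f|^2+|f|^2$, define a nonnegative operator $D$ by
$$
 \la f,Df\ra=\int\rd z\int\chi_z^2\,e(f^z)\,\rd x .
$$
Expanding the square and using $\int\chi_z^2\,\rd z=1$, we obtain
\begin{equation}\label{eq:D}
 D=1-\tfrac12\Delta+\int Y_z\,\rd z,\qquad D\ph=0,
\end{equation}
where
$$
 Y_z=\la\ph,\zeta_z\ra\,|u_z\ra\la u_z|-|u_z\ra\la\zeta_z|-|\zeta_z\ra\la u_z|,
$$
$$
 u_z=m_z^{-1}\chi_z^2\ph,\qquad \zeta_z=\chi_z^2\ph-\tfrac12\operatorname{div}(\chi_z^2\nabla\ph).
$$
By regularity and \eqref{eq:NLS}, $\|\partial_t\ph\|_{C^2}\le C$. Hence the self-adjoint operators $Y_z$ and $\partial_tY_z+i[h,Y_z]$ have kernels which are bounded by $C$ and supported in $B_z\times B_z$.

\begin{lemma}\label{lem:comp}
For every $R>0$,
$$
 \iint_{|y-z|\le R}|b_y-b_z|^2\,\rd y\,\rd z+\int\rd z\int_{B(z,R)}e(f^z)\,\rd x\le C_R\la f,Df\ra .
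$$
\end{lemma}

\begin{proof}
Differentiating the first identity in \eqref{eq:orth} gives
$m_z\nabla_zb_z=\la(\nabla_z\chi_z^2)\ph,f^z\ra$, so $|\nabla_zb_z|\le C\|\chi_zf^z\|$. Therefore
$\int|b_{z+u}-b_z|^2\rd z\le C|u|^2\la f,Df\ra$, which bounds the first term. For the second, insert $1=\int\chi_y^2\,\rd y$ and use $f^z=f^y+(b_y-b_z)\ph$:
$$
 \int_{B(z,R)}e(f^z)\le\int_{|y-z|\le R+2A}\Big(2\int\chi_y^2\,e(f^y)+C|b_y-b_z|^2\Big)\rd y .
$$
Integration over $z$ completes the proof.
\end{proof}

The fluctuations of the nuclear, electronic and total charge are the measures
$$
 \nu=\frac1\rho\sum_j\delta_{x_j}-|\ph|^2,\qquad
 \nu_e=\frac1{Z\rho}\sum_a\delta_{y_a}-1,\qquad \sigma=\nu-\nu_e .
$$
Each has total mass zero. With $\hat\sigma(p)=\int e^{-ipx}\rd\sigma$, define the multiplication operators
$$
 \cW=\frac\rho2\iint'G(x-y)\,\rd\sigma(x)\,\rd\sigma(y),\qquad
 \cF=\frac\rho{L^3}\sum_{p\ne0}\frac{|\hat\sigma(p)|^2}{p^2(1+p^2)} .
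$$
The prime means that the interaction of each point particle with itself is omitted. The fluctuation potential is $v=G*\sigma$. Only its local oscillation will matter, and we measure this by
$$
 \|v\|_z=\inf_{s\in\mathbb R}\|v-s\|_{L^2(B_z)} .
$$

\begin{lemma}\label{lem:field}
For real $\psi\in C_c^\infty(B(0,3A))$,
$$
 \rho\int\big(\|v\|_z^2+\sigma(\psi_z)^2\big)\rd z\le C_\psi\,\cF .
$$
\end{lemma}

\begin{proof}
Taking for $s$ the mean of $v$ on $B_z$, we get
$$
 \int\|v\|_z^2\,\rd z\le C\int_{|u|\le4A}\|v(\cdot+u)-v\|^2\,\rd u
 \le\frac C{L^3}\sum_{p\ne0}\frac{|\hat\sigma(p)|^2}{p^4}\min(p^2,1).
$$
Moreover $\int\sigma(\psi_z)^2\rd z=L^{-3}\sum_{p\ne0}|\hat\sigma(p)|^2|\hat\psi(p)|^2$, and $\hat\psi$ decays rapidly.
\end{proof}

Let $T_F$ be the lowest eigenvalue of $T_e$ on antisymmetric functions. We put
$$
 \cD=\sum_jD_j,\qquad \cT=T_e-T_F,
$$
where the subscript $j$ indicates action on $x_j$. The {\it relative energy} $\cH$ and the quantity $\cS$ that it will control are
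$$
 \cH=\cD+\cT+\cW,\qquad \cS=\cD+\cT+\cF .
$$
All three terms of $\cS$ are nonnegative.

\section{Structure of the proof}

We first state the estimates that are needed and deduce Theorem \ref{thm:main}. They are proved in Sections \ref{sec:apriori}--\ref{sec:conv}.

\subsection{Static estimates}

\begin{proposition}[Rigidity of the Fermi sea]\label{prop:rigid}
Let $\e>0$, let $f$ be a real function with $|f|\le1$, and let $\psi\in C_c^\infty(B(0,3A))$ be real. If $\rho$ is large, depending also on $\e$ and $\psi$, then
\begin{align}
 \pm\rho\,\nu_e(f)&\le\e\cT+C_\e N\eta,\label{eq:rigid1}\\
 \rho\int|\nu_e(\psi_z)|\,\rd z&\le\e\cT+C_{\e,\psi}N\eta .\label{eq:rigid2}
\end{align}
\end{proposition}

\begin{proposition}[Lower bound on the Coulomb energy]\label{prop:coulomb}
We have
$$
 \cW\ge c\,\cF-\tfrac12\cT-CN\rho^{-2/3}.
$$
\end{proposition}

In particular, there is $c_0>0$ such that
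\begin{equation}\label{eq:coer}
 \cH\ge c_0\cS-CN\eta .
\end{equation}
Since $\min((s+s')^2,1)\le2s^2+2|s'|$ and $\nu=\sigma+\nu_e$, Lemma \ref{lem:field} and \eqref{eq:rigid2} also give
\begin{equation}\label{eq:number}
 \rho\int\min\big(\nu(\chi_z^2)^2,1\big)\,\rd z\le C(\cS+N\eta).
\end{equation}

\subsection{Cutoff in the overcrowded cells}

Fix $g\in C_c^\infty(B(0,3A))$ with $0\le g\le1$ and $g=1$ on $B(0,2A)$. We take $g$ to be the square of a smooth function, so that $|\nabla g|^2\le Cg$. Fix a smooth $\kappa:\mathbb R\to[0,1]$ with $\kappa(s)=0$ for $s\le1$ and $\kappa(s)=1$ for $s\ge2$. For a constant $K\ge1$, to be chosen below, put
$$
 n_z=\sum_kg_z(x_k),\qquad n_{z,j}=\sum_{k\ne j}g_z(x_k),\qquad
 \kappa_{z,j}=\kappa\Big(\frac{n_{z,j}}{K\rho}\Big).
$$
The function $\kappa_{z,j}$ does not depend on $x_j$. It therefore commutes with $Y_{z,j}$, the operator $Y_z$ acting on $x_j$. Define
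$$
 \cC=\int\sum_j\kappa_{z,j}Y_{z,j}\,\rd z,\qquad \cB=\int n_z\one(n_z\ge K\rho)\,\rd z .
$$
Since $\pm Y_z\le C\one_{B_z}$, we have $\pm\cC\le C\cB$, with $C$ independent of $K$.

Let $K\ge4\sup_{t,z}\int g_z|\ph_t|^2$. If $s=n_z/\rho\ge K$, then $|\sigma(g_z)|+|\nu_e(g_z)|\ge3s/4$. Thus either $|\sigma(g_z)|\ge s/4$ or $|\nu_e(g_z)|\ge s/2$. In both cases
$s\le16K^{-1}\sigma(g_z)^2+2|\nu_e(g_z)|$. Consequently
\begin{equation}\label{eq:B}
 \cB\le CK^{-1}\cF+\e\cT+C_\e N\eta,
\end{equation}
again with constants independent of $K$.

The functional that we differentiate in time is
$$
 \cE=\cH-\cC-\rho\,\nu_e(W).
$$
By \eqref{eq:B} and \eqref{eq:rigid1}, we can fix $K$, depending only on $A,M,Z$, so that
\begin{equation}\label{eq:EH}
 \pm(\cE-\cH)\le\tfrac12c_0\cS+CN\eta .
\end{equation}
From now on constants may depend on $K$.

\begin{proposition}[Growth of the relative energy]\label{prop:growth}
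If the initial state is given by a wave function in $H^2$, then
$$
 \Big|\frac{\rd}{\rd t}\la\cE_t\ra_t\Big|\le C\big(\la\cS_t\ra_t+N\eta\big),\qquad 0\le t\le T .
$$
\end{proposition}

\begin{theorem}[Stability]\label{thm:stab}
Let $\ph_t$ be $A$-regular on $[0,T]$, $L\ge20A$ and $\rho\ge\rho_0$. For every initial state of finite kinetic energy and all $t\le T$,
$$
 \la\cS_t\ra_t\le Ce^{Ct}\big(\max(\la\cH_0\ra_0,0)+N\eta\big).
$$
\end{theorem}

\begin{proof}
Put $y(t)=\la\cE_t\ra_t+C_1N\eta$. For $C_1$ large, \eqref{eq:coer} and \eqref{eq:EH} give
$$
 y(t)\ge c\big(\la\cS_t\ra_t+N\eta\big),\qquad y(0)\le\tfrac32\la\cH_0\ra_0+CN\eta .
$$
For initial wave functions in $H^2$, Proposition \ref{prop:growth} yields $y(t)\le e^{Ct}y(0)$. At fixed $N$ and $L$ the propagator and the form $\cE_t$ are continuous on $H^1$, so this inequality extends to $H^1$. It is linear in the state, so it also holds for mixed states.
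\end{proof}

\subsection{Initial states and local density matrices}

\begin{lemma}\label{lem:init}
In both cases of Theorem \ref{thm:main}, $\la\cH_0\ra_0\le CN(\delta+\eta)$.
\end{lemma}

\begin{proposition}\label{prop:marg}
Let $s=N^{-1}\la\cS_t\ra_t+\eta$. The left sides of \eqref{eq:main1} and \eqref{eq:main2} are at most $C_R\sqrt s$ and $C_R\sqrt{ks}$, respectively.
\end{proposition}

Theorem \ref{thm:stab} and Lemma \ref{lem:init} show that $s\le Ce^{Ct}(\delta+\eta)$. Theorem \ref{thm:main} now follows from Proposition \ref{prop:marg}. \qed

\section{Apriori bounds}\label{sec:apriori}

\noindent{\it Proof of Proposition \ref{prop:rigid}.}
Let $\Pi$ be the projection onto $ZN$ plane waves of lowest energy $\epsilon(p)=Mp^2/2$, counted with spin. Let $\epsilon_F$ be the highest occupied level. The Fermi momentum is comparable to $\rho^{1/3}$. Counting lattice points in a spherical shell therefore gives
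\begin{equation}\label{eq:shell}
 \#\{p:|\epsilon(p)-\epsilon_F|\le s\}\le CL^3\rho^{2/3}\big(s\rho^{-1/3}+L^{-1}\big)
 =CN\big(s\rho^{-2/3}+N^{-1/3}\big)
\end{equation}
for $1\le s\le2\epsilon_F$. With $\Omega=1+|\epsilon-\epsilon_F|$, summation over dyadic $s$ shows that
\begin{equation}\label{eq:Omega}
 \Tr\Pi\Omega^{-1}\le CN\eta .
\end{equation}

Let $0\le\gamma_e\le1$ be the one-particle density matrix of the electrons in an arbitrary state. Put
$$
 Q=\gamma_e-\Pi,\qquad Q_*=\Pi^\perp\gamma_e\Pi^\perp+\Pi(1-\gamma_e)\Pi .
$$
Then $0\le Q_*\le1$, and $Q^2\le Q_*$ because $\gamma_e^2\le\gamma_e$. Since $\Tr Q=0$, we have $\la\cT\ra=\Tr|\epsilon-\epsilon_F|Q_*$. By \eqref{eq:shell},
$$
 \Tr Q_*\le s^{-1}\la\cT\ra+CsN\eta,\qquad \Tr\Omega Q_*\le2\la\cT\ra+CN\eta .
$$
The density of $\Pi$ is constant, so $\rho\la\nu_e(f)\ra=Z^{-1}\Tr fQ$. The two diagonal blocks of $Q$ contribute at most $\Tr Q_*$ to $|\Tr fQ|$. For the off-diagonal blocks we use \eqref{eq:Omega}:
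$$
 |\Tr\Pi f\Pi^\perp Q|\le\|\Omega^{-1/2}\Pi\|_{HS}\,\|Q\Omega^{1/2}\|_{HS}
 \le C(N\eta)^{1/2}\big(\la\cT\ra+N\eta\big)^{1/2}.
$$
Choosing $s$ large, depending on $\e$, proves \eqref{eq:rigid1}.

To prove \eqref{eq:rigid2} we localize the state according to the local electron numbers. Let ${\cal Z}\subset\Lambda$ be any translate of the cubic lattice of spacing $L/\lceil L\rceil$, and put $s_z=\nu_e(\psi_z)$. By averaging over translates, it suffices to bound $\rho\sum_{z\in\cal Z}|s_z|$.

Take a real $\vartheta\in C_c^\infty(-1,1)$ with $\int\vartheta^2=1$, and put $\tau=\rho^{-2/3}$. For a normalized wave function $\Psi$ and $\xi\in\mathbb R^{\cal Z}$, define
$$
 \Psi_\xi=\Psi\prod_{z\in\cal Z}\tau^{-1/2}\vartheta\Big(\frac{s_z-\xi_z}\tau\Big).
$$
This function has the same permutation symmetry as $\Psi$, and $\int|\Psi_\xi|^2\rd\xi=|\Psi|^2$. Since $\int\vartheta\vartheta'=0$, all cross terms in the kinetic energy vanish, and
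$$
 \int\la\Psi_\xi,\cT\Psi_\xi\ra\,\rd\xi
 =\la\cT\ra+\frac{M\|\vartheta'\|^2}{2\tau^2}\Big\la\sum_{a,z}|\nabla_{y_a}s_z|^2\Big\ra
 \le\la\cT\ra+\frac{C_\psi N}{\tau^2\rho^2}.
$$
The function $f_\xi=\sum_z\operatorname{sgn}(\xi_z)\psi_z$ is bounded by $C_\psi$. On the support of $\Psi_\xi$ we have $|s_z|\le\operatorname{sgn}(\xi_z)s_z+2\tau$, hence
$$
 \rho\sum_z|s_z|\le\rho\,\nu_e(f_\xi)+CN\tau .
$$
Apply \eqref{eq:rigid1} to $\Psi_\xi$ and $f_\xi/C_\psi$, and integrate over $\xi$. As $\tau=(\tau\rho)^{-2}\le\eta$, this proves \eqref{eq:rigid2}. \qed

\bigskip\noindent{\it Proof of Proposition \ref{prop:coulomb}.}
We use the formula of \cite{FL},
$$
 \frac1{4\pi|x|}=\frac1{4\pi^2}\int_0^\infty(\one_{B(0,s)}*\one_{B(0,s)})(x)\,\frac{\rd s}{s^5},\qquad x\in\mathbb R^3 .
$$
Put $r=\rho^{-1/3}$ and let $w$ be the part of this integral with $s<r$. Then $w\ge0$ is supported in $B(0,2r)$ and $\hat w(0)=Cr^2$. On $\Lambda$ we can write $G=G_r+w-L^{-3}\hat w(0)$, where $G_r$ has mean zero and
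$$
 \hat G_r(p)=\frac4{p^2}\int_{r|p|}^\infty\frac{(\sin s-s\cos s)^2}{s^5}\,\rd s,\qquad p\ne0 .
$$
This is bounded above and below by multiples of $p^{-2}(1+r^2p^2)^{-1}$. In particular $G_r(0)\le C/r$. Restoring the self-interactions and using $\sum q_\alpha^2\le2N$, we get
$$
 \frac\rho2\iint'G_r\,\rd\sigma\,\rd\sigma\ge c\,\cF-\frac{CN}{\rho r}.
$$
The constant $-L^{-3}\hat w(0)$ contributes a positive amount, because $\iint'\rd\sigma\,\rd\sigma=-\rho^{-2}\sum q_\alpha^2$. The absolutely continuous part of $\sigma$ is bounded, so its contribution to the term with $w$ is $O(Nr^2)$. Therefore
\begin{equation}\label{eq:Wsplit}
 \cW\ge c\,\cF-CN\rho^{-2/3}+\frac1\rho\sum_{\alpha<\beta}q_\alpha q_\beta\,w(r_\alpha-r_\beta).
\end{equation}

If the ball $B(u,s)$ contains $m_+$ nuclei and $m_-$ electrons, the sum of $q_\alpha q_\beta$ over the pairs in this ball equals
$$
 \tfrac12\big[(m_+-m_-/Z)^2-m_+-m_-/Z^2\big].
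$$
This is nonnegative if $m_+=0$ or $m_-=0$. Otherwise it is at least $-2m_-$, since $x^2-x\ge-1/4$. Let $d(y)$ be the distance from $y$ to the nearest nucleus. Integrating over $u\in\Lambda$ and $s<r$, we find that the last term of \eqref{eq:Wsplit} is at least $-\sum_aV(y_a)$, where
$$
 V(y)=\frac C\rho\,\frac{\one(d(y)\le2r)}{d(y)},\qquad \int V^{5/2}\le CN\rho^{-5/2}r^{1/2}.
$$
For fixed positions of the nuclei, the Lieb--Thirring inequality \eqref{eq:LT} and Young's inequality give
$$
 \sum_aV(y_a)\le\rho^{-4/3}\sum_a(1-\Delta_{y_a})+C\rho^2\int V^{5/2}
 \le C\rho^{-4/3}\cT+CN\rho^{-2/3}.
$$
In the last step we used $T_F\le CN\rho^{2/3}$. For large $\rho$ the coefficient of $\cT$ is at most $1/2$. \qed

\section{Evolution of the local projections}

We need two properties of the one-particle operator $D$. The first says that the linear flow generated by $h_t$ changes it at a bounded relative rate.

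\begin{lemma}\label{lem:Ddot}
$\pm\big(\partial_tD+i[h,D]\big)\le CD$.
\end{lemma}

\begin{proof}
By \eqref{eq:D} the left side is a continuous form on $H^1$. It is therefore enough to bound $\frac{\rd}{\rd t}\la f,Df\ra$ for smooth solutions of $i\partial_tf=hf$. For such a solution,
$$
 \partial_tf^z=-ihf^z-\dot b_z\ph .
$$
Differentiating $\la\chi_z^2\ph,f^z\ra=0$ gives $m_z\dot b_z=-i\la[h,\chi_z^2]\ph,f^z\ra$. Hence $|\dot b_z|\le C\|f^z\|_{L^2(B_z)}$. With the flux
$J(f)=\im\big(\bar f\,\nabla f+\tfrac12\nabla\bar f\,\Delta f\big)$, a direct computation gives
$$
 \frac{\rd}{\rd t}\int\chi_z^2\,e(f^z)=\int\nabla\chi_z^2\cdot J(f^z)
 +\int\chi_z^2\,\nabla W\cdot\im\big(f^z\nabla\overline{f^z}\big)-2\re\big(\dot b_z\la f^z,\zeta_z\ra\big).
$$
The last two terms are at most $C\int_{B_z}e(f^z)$ in absolute value, and Lemma \ref{lem:comp} applies to them.

The flux contains second derivatives of $f$, and we must integrate over $z$ before estimating it. Since $\int\chi_y^2\,\rd y=1$ and $\int\nabla\chi_z^2\,\rd z=0$,
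$$
 \int\rd z\int\nabla\chi_z^2\cdot J(f^z)=\iint\rd y\,\rd z\int\chi_y^2\,\nabla\chi_z^2\cdot\big(J(f^z)-J(f^y)\big).
$$
Only $|y-z|\le4A$ contributes. We have $f^z=f^y+\beta\ph$ with $\beta=b_y-b_z$, so every term of $J(f^z)-J(f^y)$ contains $\beta$ or $\bar\beta$. The only term with two derivatives on $f^y$ is $\frac12\im(\bar\beta\,\nabla\bar\ph\,\Delta f^y)$, and there we integrate by parts once. The inner integral is thus bounded in absolute value by
$$
 C|\beta|^2+C\int_{B_y}e(f^y).
$$
Another application of Lemma \ref{lem:comp} finishes the proof.
\end{proof}

The second property lets us replace the commutator of $Y_z$ with a potential by a multiplication operator. No derivative of the potential is needed.

\begin{lemma}\label{lem:comm}
For real $V\in L^2(B_z)$ put $\lambda_z(V)=\la\ph,i[V,Y_z]\ph\ra$. Then $|\lambda_z(V)|\le C\|V\|_z$, and
$$
 \Big|\la f,i[V,Y_z]f\ra-\lambda_z(V)\frac{\|\chi_zf\|^2}{m_z}\Big|
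 \le C\|V\|_z^2\,\|f\|^2_{L^2(B_z)}+C\|f^z\|^2_{L^2(B_z)} .
$$
\end{lemma}

\begin{proof}
The commutator does not change when a constant is subtracted from $V$. The kernel of $Y_z$ is bounded, so the commutator is an operator on $L^2(B_z)$ of norm at most $C\|V\|_z$. Writing $f=b_z\ph+f^z$ and using \eqref{eq:orth}, we get
$$
 \big|\la f,i[V,Y_z]f\ra-|b_z|^2\lambda_z(V)\big|\le C\|V\|_z\|f\|_{L^2(B_z)}\|f^z\|_{L^2(B_z)} .
$$
By \eqref{eq:orth}, replacing $|b_z|^2$ by $\|\chi_zf\|^2/m_z$ produces an error of the same size. The Schwarz inequality completes the proof.
\end{proof}

\section{Growth of the relative energy}

\noindent{\it Proof of Proposition \ref{prop:growth}.}
Expanding the definition of $\cW$ shows that
$$
 H=\sum_jh_j+T_e-\rho\,\nu_e(W)+\cW+{\rm const}(t).
$$
Hence $\cE-H=\sum_j(D-h)_j-\cC+{\rm const}(t)$, where $D-h=1-W+\int Y_z\,\rd z$. At fixed $N$ and $L$ this difference is bounded, smooth in $t$, and preserves $H^2$. The propagator also preserves $H^2$, which is the domain of $H_C$. The derivative of $\la\cE_t\ra_t$ is therefore the expectation of
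$$
 \partial_t\cE+i[H,\cE-H]=(I)-(II)+(III),
$$
where, with $\theta_{z,j}=1-\kappa_{z,j}$,
\begin{align*}
 (I)&=\sum_j\big(\partial_tD+i[h,D]\big)_j-\rho\,\nu_e(\partial_tW),\\
 (II)&=\partial_t\cC+i\Big[\sum_kh_k,\cC\Big],\\
 (III)&=\partial_t\cW+\int\sum_j\theta_{z,j}\,i[\cW,Y_{z,j}]\,\rd z .
\end{align*}
We bound each expectation by $C(\la\cS\ra+N\eta)$. For $(I)$ this follows from Lemma \ref{lem:Ddot} and \eqref{eq:rigid1}. Below, $\Psi$ is the wave function at time $t$.

\medskip\noindent{\it The term $(II)$.} We have
$$
 (II)=\int\sum_j\kappa_{z,j}\big(\partial_tY_z+i[h,Y_z]\big)_j\,\rd z
 +\int\sum_{j\ne k}i\big[-\tfrac12\Delta_{x_k},\kappa_{z,j}\big]Y_{z,j}\,\rd z .
$$
The first part is bounded by $C\cB$, for the same reason as $\cC$. The expectation of a summand in the second part is
\begin{equation}\label{eq:flux}
 \re\big\la-i\nabla_{x_k}\Psi,(\nabla_{x_k}\kappa_{z,j})Y_{z,j}\Psi\big\ra .
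\end{equation}
Put $I_j=\one_{B_z}(x_j)\one(K\rho\le n_{z,j}\le2K\rho)$. The function $\nabla_{x_k}\kappa_{z,j}$ is independent of $x_j$, and $|\nabla g|^2\le Cg$. So the absolute value of \eqref{eq:flux} is at most
$$
 \frac C\rho\int I_j\Big(\one_{B(z,3A)}(x_k)|\nabla_{x_k}\Psi|^2+g_z(x_k)|\Psi|^2\Big),
$$
where we integrate over all particle variables. If $I_j=1$, then $n_z=n_{z,j}+1$. In that case $B_z$ contains at most $2K\rho+1$ nuclei, and $n_{z,k}\ge K\rho$ for every $k$. Thus
$$
 \sum_{j\ne k}I_j\le C\rho\,\one(n_{z,k}\ge K\rho).
$$
After summing over $j,k$ and integrating over $z$, the term containing $|\Psi|^2$ is bounded by $C\la\cB\ra$.

For the gradient term, fix all variables except $x_k$ and call the resulting function $f$. The set $E=\{z:n_{z,k}\ge K\rho\}$ does not depend on $x_k$. By $f=f^z+b_z\ph$, Lemma \ref{lem:comp} and \eqref{eq:orth},
$$
 \int_E\rd z\int_{B(z,3A)}|\nabla f|^2\le C\la f,Df\ra+C\int_E\|f\|^2_{L^2(B_z)}\rd z .
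$$
Integrating over the other variables and summing over $k$, we conclude that $|\la(II)\ra|\le C\la\cD+\cB\ra$. By \eqref{eq:B}, this is the required bound.

\medskip\noindent{\it The term $(III)$.} Put $v_j=v-\rho^{-1}G(\cdot-x_j)$. This function does not depend on $x_j$, and neither does $\cW-v_j(x_j)$. Hence $[\cW,Y_{z,j}]$ is the operator $[v_j,Y_z]$ acting on $x_j$. The Coulomb potential is locally square integrable, so
\begin{equation}\label{eq:vj}
 \|v_j-v\|_z\le C/\rho .
\end{equation}
For $x_j\in B_z$ we have $\theta_{z,j}=\theta_z$, where $\theta_z=1-\kappa\big((n_z-1)/(K\rho)\big)$. In particular
\begin{equation}\label{eq:cap}
 \sum_j\theta_{z,j}\one_{B_z}(x_j)\le\theta_zn_z\le C\rho .
\end{equation}

We apply Lemma \ref{lem:comm} in the variable $x_j$, with $V=v_j$ and all other variables fixed. By Lemma \ref{lem:comp}, \eqref{eq:vj} and \eqref{eq:cap}, the errors add up to at most
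$$
 C\la\cD\ra+C\rho\int\big\la\|v\|_z^2+\rho^{-2}\big\ra\,\rd z .
$$
Next we replace $\lambda_z(v_j)$ by $\lambda_z(v)$. By \eqref{eq:vj} and \eqref{eq:cap}, this costs at most $CL^3$. Since $L^3=N/\rho\le N\eta$, Lemma \ref{lem:field} now gives
\begin{equation}\label{eq:III1}
 \Big\la\int\sum_j\theta_{z,j}\,i[\cW,Y_{z,j}]\,\rd z\Big\ra
 =\rho\int\Big\la\lambda_z(v)\,\theta_z\Big(1+\frac{\nu(\chi_z^2)}{m_z}\Big)\Big\ra\rd z
 +O\big(\la\cS\ra+N\eta\big).
\end{equation}

The leading part is cancelled by $\partial_t\cW$. Indeed, \eqref{eq:NLS} and $D\ph=0$ imply
$$
 \partial_t|\ph|^2=2\im(\bar\ph\,h\ph)=-2\int\im(\bar\ph\,Y_z\ph)\,\rd z .
$$
Since $\lambda_z(v)=-2\im\la v\ph,Y_z\ph\ra$, it follows that
\begin{equation}\label{eq:III2}
 \partial_t\cW=-\rho\int v\,\partial_t|\ph|^2=-\rho\int\lambda_z(v)\,\rd z .
\end{equation}
Adding \eqref{eq:III1} and \eqref{eq:III2}, we are left with the expectation of the multiplication operator
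$$
 \rho\int\lambda_z(v)\Big(\theta_z\frac{\nu(\chi_z^2)}{m_z}-(1-\theta_z)\Big)\rd z .
$$
By \eqref{eq:cap} we have $\theta_z|\nu(\chi_z^2)|\le C$. Also $1-\theta_z\le\one(n_z\ge K\rho)$. The absolute value of this operator is therefore at most
$$
 C\rho\int\Big(\|v\|_z^2+\min\big(\nu(\chi_z^2)^2,1\big)\Big)\rd z+C\cB .
$$
Lemma \ref{lem:field}, \eqref{eq:number} and \eqref{eq:B} bound this by $C(\cS+N\eta)$. \qed

\section{Proof of the convergence}\label{sec:conv}

\noindent{\it Proof of Lemma \ref{lem:init}.}
In case (a), $\la\cD\ra_0=\la\cT\ra_0=0$. The measures $\nu$ and $\nu_e$ are independent and have mean zero, so
$$
 \la\cW\ra_0=-\frac\rho{2N}\iint G(x-y)|\ph_0(x)|^2|\ph_0(y)|^2
 -\frac1{2Z^2\rho}\iint G(x-y)|\Pi(x,y)|^2 ,
$$
with a sum over spins in the last term. Both integrals are nonnegative, because $\hat G\ge0$ and $\Pi$ is diagonal in momentum. Thus $\la\cH_0\ra_0\le0$.

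If $\ph_0=1$, then $H_C-T_F=T_b+\cT+\cW$. The state just considered shows that $E_0\le T_F$. In case (b) we therefore have $\la T_b+\cT+\cW\ra_0\le\delta N$. By Proposition \ref{prop:coulomb},
$$
 \la\cT+\cW\ra_0\le\delta N,\qquad \la T_b\ra_0\le\delta N+CN\eta .
$$
For $\ph=1$ the number $b_z$ minimizes $\int\chi_z^2|f-b|^2$. The Poincar\'e inequality on $B_z$ then gives $\cD\le CT_b$, and the lemma follows. \qed

\bigskip\noindent{\it Proof of Proposition \ref{prop:marg}.}
Recall that $B=B(z,R)\supset B_z$. Write $\gamma_t=\sum_i|f_i\ra\la f_i|$ and put
$$
 a_z=\rho^{-1}\sum_i|b_z(f_i)|^2,\qquad d_z=\rho^{-1}\sum_i\|f_i^z\|^2_{L^2(B)} .
$$
We denote averages over $z\in\Lambda$ by ${\rm Av}$. By \eqref{eq:orth} and Lemma \ref{lem:comp}, ${\rm Av}\,a_z\le C$ and ${\rm Av}\,d_z\le C_Rs$. The decomposition $f_i=b_z(f_i)\ph+f_i^z$ gives
$$
 \Tr\Big|\rho^{-1}\one_B\gamma_t\one_B-a_z|\one_B\ph\ra\la\one_B\ph|\Big|\le C_R\sqrt{a_zd_z}+d_z .
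$$
The second identity in \eqref{eq:orth} gives $|a_z-1|\le C|\la\nu(\chi_z^2)\ra|+Cd_z$. By Lemma \ref{lem:field} and \eqref{eq:rigid2},
${\rm Av}\,|\la\nu(\chi_z^2)\ra|\le C(\sqrt s+s)$. The left side of \eqref{eq:main1} is thus at most $C_R(\sqrt s+s)$. It is also at most $2|B|$, so it is bounded by $C_R\sqrt s$.

We turn to \eqref{eq:main2}. Since $\sum_j\chi_z^2(x_j)\le CN_B$, there is $c_1>0$ such that $N_B<c_1\rho$ implies $\nu(\chi_z^2)\le-m_z/2$. By \eqref{eq:number},
$$
 {\rm Av}\,\la\one(N_B<c_1\rho)\ra\le Cs .
$$
We may assume $k\le c_1\rho$, because otherwise $ks\ge c_1$ and the bound is trivial.

The operator $N_B^+=\sum_j(\one_B-\pi_{t,B})_j$ commutes with $N_B$, and $\la N_B^+\ra\le\rho\,d_z$. Consider the subspace $N_B=m\ge k$. On it, the average of $\pi_{t,B}^{\otimes k}$ over all choices of $k$ nuclei in $B$ is at least $1-kN_B^+/m$. Hence
$$
 \e_z:=1-\Tr\pi_{t,B}^{\otimes k}\gamma^{(k)}_{t,B}\le\la\one(N_B<c_1\rho)\ra+k\,d_z/c_1,
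 \qquad {\rm Av}\,\e_z\le C_Rks .
$$
The operator $\gamma^{(k)}_{t,B}$ is nonnegative, and its trace lies in $[1-\e_z,1]$. We complete it to trace one by adding a multiple of $\pi_{t,B}^{\otimes k}$. For a density matrix $\gamma$ and a rank one projection $\pi$ one has $\Tr|\gamma-\pi|\le2(1-\Tr\pi\gamma)^{1/2}$. It follows that
$$
 \Tr\big|\gamma^{(k)}_{t,B}-\pi_{t,B}^{\otimes k}\big|\le3\sqrt{\e_z}.
$$
Averaging over $z$ completes the proof. \qed

\section{Appendix on the periodic box}

We record two standard facts in the form used above.

The Lieb--Thirring inequality \cite{LT} states that $\Tr(-\Delta)\gamma\ge c\int\varrho_\gamma^{5/3}$ for every operator $0\le\gamma\le1$ on $L^2(\mathbb R^3;\mathbb C^2)$ with density $\varrho_\gamma$. Now let $0\le\gamma\le1$ act on $L^2(\Lambda;\mathbb C^2)$, and fix a nonzero $\psi\in C_c^\infty(B(0,1))$ with $0\le\psi\le1$. Apply the inequality to $\psi_z\gamma\psi_z$ and integrate over $z$. Since
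$$
 \int\Tr(-\Delta)\psi_z\gamma\psi_z\,\rd z=\|\psi\|^2\Tr(-\Delta)\gamma+\|\nabla\psi\|^2\Tr\gamma,
$$
we obtain, uniformly in $L\ge3$,
\begin{equation}\label{eq:LT}
 \Tr(1-\Delta)\gamma\ge c\int_\Lambda\varrho_\gamma^{5/3}.
\end{equation}

\begin{lemma}\label{lem:periodic}
Let $\ph_0$ and $U$ be smooth and $L_0\mathbb Z^3$-periodic in space, and let $|\ph_0|^2$ have mean one. Then \eqref{eq:NLS} has a global smooth periodic solution, which is the same for all $L\in L_0\mathbb N$. For every $T$ it is $A$-regular on $[0,T]$, with $A$ independent of $L$.
\end{lemma}

\begin{proof}
For periodic $\ph$, the function $\Phi=G*|\ph|^2$ is the periodic solution of $-\Delta\Phi=|\ph|^2-1$ with mean zero. It does not depend on $L$, so we may work on the torus of side $L_0$. Elliptic regularity and the Sobolev and product inequalities give, for $m\ge1$,
$$
 \|\Phi\ph\|_{H^m}\le C_{m,L_0}\big(\|\Phi\|_\infty\|\ph\|_{H^m}+\|\Phi\|_{W^{m,3}}\|\ph\|_{L^6}\big)
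 \le C_{m,L_0}\|\ph\|^2_{H^1}\|\ph\|_{H^m}.
$$
In the same way the nonlinearity is locally Lipschitz on $H^m$. A smooth solution therefore exists as long as its $H^1$ norm stays bounded.

The mass is conserved. The energy
$\int\big(\frac12|\nabla\ph|^2+U|\ph|^2+\frac12|\nabla\Phi|^2\big)$
has time derivative $\int\partial_tU\,|\ph|^2$. So the $H^1$ norm is bounded on $[0,T]$, and by Gronwall's inequality so are all higher norms. Finally, every ball of radius $L_0$ contains a period cell, on which $|\ph_t|^2$ has integral $L_0^3$.
\end{proof}

\end{document}
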